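\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[T1]{fontenc}
\usepackage[centering,vscale=0.72,hscale=0.72]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bbA}{\mathbb A}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
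\newcommand{\cX}{\mathcal X}
\newcommand{\kb}{\overline{\kappa}}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Symplectic cohomology and log Calabi-Yau varieties]{Non-nilpotent classes in symplectic cohomology and applications to log Calabi-Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
McLean asked to what extent the logarithmic Kodaira dimension of a smooth affine variety is determined by its symplectic structure.
We settle the log Calabi-Yau case of this question in all dimensions: a smooth affine variety which is symplectomorphic to an affine log Calabi-Yau variety has logarithmic Kodaira dimension zero.
The main step is to show that positive logarithmic Kodaira dimension forces symplectic cohomology modulo $2$ to contain a non-nilpotent class of positive degree, for every choice of grading.
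We obtain this class by filtering the Floer complex by the pole order of a regular function, and by iterating the Frobenius map in the Ganatra-Pomerleano spectral sequence.
As a further application, an affine variety symplectomorphic to a cotangent bundle has logarithmic Kodaira dimension at most zero.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivations}
Let $U$ be a smooth complex affine variety, and write $U=X\setminus D$ with $X$ smooth projective and $D$ a simple normal crossing divisor.
The first invariant in the classification of such varieties is the logarithmic Kodaira dimension $\kb(U)=\kappa(X,K_X+D)$.
The variety $U$ also carries a natural symplectic structure (see \cite{Seidel}), which forgets much of the algebraic geometry.
For instance, the Koras-Russell cubic is symplectomorphic to $\bbC^3$ (\cite{CM}).
McLean \cite{McLean_uniruled} asked how much of $\kb(U)$ is remembered by the symplectic structure, and proved that it is remembered when $U$ is an acyclic surface.

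The log Calabi-Yau case, where $K_X+D\sim_\bbQ0$, is the one relevant to mirror symmetry.
The mirror is constructed from the pair $(X,D)$, while its ring of functions is expected to be the symplectic invariant $\SH^0(U)$ (see \cite{GHK,Pascaleff,Pomerleano}).
It is therefore natural to ask whether another affine structure on the same symplectic manifold can have a different logarithmic Kodaira dimension.
The first Chern class does not decide this.
The smooth hypersurfaces $x_0^d+\dots+x_n^d=1$ all have trivial canonical bundle, and $\kb$ equals $-\infty$, $0$ or $n$ according as $d$ is less than, equal to or greater than $n+1$.

The symplectic cohomology of a log Calabi-Yau variety lives in a bounded range of degrees.
When $\kb>0$, the Floer complex has generators of arbitrarily large degree.
This alone proves nothing, because blowing up the boundary of a log Calabi-Yau pair also creates such generators, and those cancel.
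In this paper, we show that they cannot all cancel when $\kb>0$.

\subsection{Main results}
Throughout the paper, varieties are irreducible, of positive dimension and defined over $\bbC$.
Symplectic cohomology is taken with coefficients in $\bbF_2$.

\subsubsection{Log Calabi-Yau varieties}
We call a smooth affine variety \emph{log Calabi-Yau} if it has a simple normal crossing compactification $(X,D)$, with $D$ supporting an ample divisor, such that $K_X+D\sim_\bbQ0$ (Definition~\ref{def:logCY}).

\begin{theorem}[Theorem~\ref{thm:logCY}]\label{intro:logCY}
Let $U$ and $V$ be symplectomorphic smooth affine varieties.
If $U$ is log Calabi-Yau, then $\kb(V)=0$.
\end{theorem}

There is no assumption on the dimension, on the strata of $D$, or on the variety $V$.
In particular, the log minimal models of $V$ may be singular, and the logarithmic pluricanonical forms of $V$ may have common zeros inside $V$.

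We do not answer McLean's question in full.
We do not know whether the hypothesis on $U$ can be weakened to $\kb(U)=0$, and our method does not distinguish between two positive values of $\kb$.

\subsubsection{Non-nilpotent classes}
A \emph{grading} of $U$ is a smooth trivialization of a positive power of its canonical bundle.
It makes $\SH^*(U)$ into a $\bbQ$-graded algebra, with the unit in degree $0$.

\begin{theorem}[Theorem~\ref{thm:nonnilpotent}]\label{intro:nonnilpotent}
Let $U$ be a smooth affine variety with $\kb(U)\geq1$.
For every grading of $U$, the algebra $\SH^*(U)$ contains a non-nilpotent homogeneous element of positive degree.
\end{theorem}

Let us outline the proof.
Ganatra and Pomerleano \cite{GP} constructed a multiplicative spectral sequence converging to $\SH^*(U)$, whose first page contains a polynomial variable $t_i$ for each component $D_i$ of $D$.
The degree of $t_i$ is $2a_i$, where $a_i$ is the logarithmic discrepancy of the grading along $D_i$.
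We have to control the differentials both into and out of the powers of these classes.

For the incoming differentials, we use $\kb(U)\geq1$ to find a nonconstant regular function $f$ on $U$ whose poles are bounded by a multiple of $\sum a_iD_i$ (Lemma~\ref{lem:function}).
We prove that the Floer differential does not increase the pole order of $f$ (Theorem~\ref{thm:filtration}).
This uses only a general fiber of $f$, so the singularities of the logarithmic pluricanonical divisors play no role.
If $D_1$ is a pole of $f$ minimizing the ratio of discrepancy to pole order, then for degree reasons no power of $t_1$ is ever a boundary (Proposition~\ref{prop:persistent}).

For the outgoing differentials, we use that squares are cycles in characteristic $2$.
So a suitable power of any class survives any given finite number of pages.
A noetherian argument shows that from some page on, the spectral sequence lies below a line whose slope is realized by a class with no power a boundary.
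The powers of this class only support differentials of bounded length, hence one of them survives forever (Lemma~\ref{lem:frobenius}).

Theorem~\ref{intro:nonnilpotent} gives the inequality $\kb(V)\leq0$ in Theorem~\ref{intro:logCY}.
We exclude $\kb(V)=-\infty$ by combining the logarithmic bend-and-break of Chen-Tseng \cite{CT} with McLean's theory of uniruled Liouville domains (Proposition~\ref{prop:negative}).

\subsubsection{Further applications}
Among pairs with $K_X+D$ nef, the Calabi-Yau condition itself is symplectic.

\begin{corollary}[Corollary~\ref{cor:nef}]
Let $(X,D)$ be a good compactification of a smooth affine variety $V$ with $K_X+D$ nef.
If $V$ is symplectomorphic to a log Calabi-Yau variety, then $K_X+D\sim_\bbQ0$.
\end{corollary}

\begin{corollary}[Corollary~\ref{cor:cotangent}]
A smooth affine variety symplectomorphic to the cotangent bundle of a closed manifold has $\kb\leq0$.
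\end{corollary}

\subsection{Related works}
The closest earlier work is \cite{McLean_uniruled}.
Besides the theorem on acyclic surfaces, it shows that certain threefolds with $\kb=2$ are not symplectomorphic to varieties of log general type.
The nonvanishing of symplectic cohomology for $\kb\geq0$ is due to Zhou \cite{Zhou}, see also \cite{Cho}.
For projective threefolds, the symplectic deformation invariance of Kodaira dimension is studied in \cite{Wu}.

The description of Hamiltonian orbits near $D$ goes back to \cite{Seidel,McLean_growth}, and we rely on the spectral sequence of \cite{GP} throughout.
We refer to \cite{Pascaleff,GP,Pomerleano} for the symplectic cohomology of log Calabi-Yau varieties.
Filtrations by winding numbers in the base of a Lefschetz fibration appear in \cite{McLean_Lefschetz}, and Theorem~\ref{thm:filtration} is an analog for an arbitrary regular function.
The use of $p$-th powers and noetherianity in spectral sequences is classical in group cohomology (\cite{Evens,Quillen}).
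In \S\ref{subsec:lines}, we use the minimal degree argument of Koll\'ar and Ruan (\cite{Kollar,Ruan}), together with the method of imposing tangency conditions by root stacks (\cite{Cadman,ACW}).

\section{Basic definitions and examples}

In this section, we fix our conventions on affine varieties and gradings, and recall the Ganatra-Pomerleano spectral sequence.

\subsection{Affine varieties as symplectic manifolds}
Let $U$ be a smooth affine variety of dimension $n$.
A \emph{good compactification} of $U$ is a smooth projective variety $X$ with a simple normal crossing divisor $D=D_1+\dots+D_k$, such that $U=X\setminus D$ and
\[H=\sum_i w_iD_i\]
is ample for some positive integers $w_i$, which we fix.
Good compactifications exist by resolution of singularities.
Blowing up a smooth center contained in $D$ and having normal crossings with $D$ produces another one.

Choose a positively curved metric on $\cO(H)$, and let $s$ be the canonical section.
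The large sublevel sets of the plurisubharmonic function $-\log\lVert s\rVert$ are Liouville domains, whose completion $\widehat U$ depends only on $U$ up to isomorphism (\cite[\S4b]{Seidel}).
We say that $U$ and $V$ are \emph{symplectomorphic} if $\widehat U$ and $\widehat V$ are.
The symplectomorphism can then be chosen exact (\cite[Lemma 11.2]{CE}), so it induces an isomorphism $\SH^*(U)\simeq\SH^*(V)$.

\begin{definition}\label{def:logCY}
The variety $U$ is \emph{log Calabi-Yau} if it has a good compactification with $K_X+D\sim_\bbQ0$.
\end{definition}

\begin{example}
The complement of a simple normal crossing anticanonical divisor in a Fano manifold is log Calabi-Yau.
So are algebraic tori, and products of log Calabi-Yau varieties.
\end{example}

\begin{lemma}\label{lem:klt}
Let $(X,D)$ be a good compactification, and $L$ a $\bbQ$-divisor numerically equivalent to $K_X+D$.
Then $L\sim_\bbQ K_X+\Delta$ for a big effective $\bbQ$-divisor $\Delta$ such that $(X,\Delta)$ is klt.
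\end{lemma}

\begin{proof}
Take a small rational $\epsilon>0$.
The divisor $\epsilon H+L-K_X-D$ is ample, so it is $\bbQ$-linearly equivalent to a small multiple $A$ of a general very ample divisor.
Set $\Delta=D-\epsilon H+A$.
\end{proof}

\subsection{Gradings and discrepancies}

\begin{definition}
A \emph{grading} of $U$ is a nowhere vanishing smooth section $\Omega$ of $K_U^{\otimes e}$, for some $e\geq1$.
\end{definition}

A grading assigns to each nondegenerate Hamiltonian orbit a degree in $\frac1e\bbZ$.
The Floer differential has degree $1$ and the product has degree $0$.
Gradings are transported up to homotopy by symplectomorphisms, and the induced isomorphisms on $\SH^*$ preserve degrees.

Let $(X,D)$ be a good compactification.
Since $\Omega$ trivializes $\cO(e(K_X+D))$ over $U$, it defines a relative Chern class in $H^2(X,U;\bbZ)=\bigoplus_i\bbZ[D_i]$.
We write this class as $eL$, where
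\begin{equation}\label{eq:L}
L=\sum_ia_iD_i,\qquad a_i\in\tfrac1e\bbZ,
\end{equation}
and call the $a_i$ the \emph{discrepancies} of $\Omega$.
Concretely, $ea_i$ is the winding number of $\Omega$ around $D_i$, measured against a local generator of $\cO(e(K_X+D))$.

\begin{lemma}\label{lem:discrepancy}
The divisor $L$ is numerically equivalent to $K_X+D$.
If $\pi\colon(X',D')\to(X,D)$ is a morphism of good compactifications of $U$, and $L'$ is the divisor \eqref{eq:L} on $X'$, then $L'\geq\pi^*L$.
\end{lemma}

\begin{proof}
The image of the relative Chern class in $H^2(X,\bbZ)$ is the class of $e(K_X+D)$, which gives the first claim.
Logarithmic forms pull back to logarithmic forms, so $K_{X'}+D'=\pi^*(K_X+D)+E$ with $E$ effective and supported on $D'$.
Relative Chern classes are natural and additive, hence $L'=\pi^*L+E$.
\end{proof}

\subsection{The Ganatra-Pomerleano spectral sequence}\label{subsec:GP}
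For $I\subset\{1,\dots,k\}$, let $D_I=\bigcap_{i\in I}D_i$.
Let $S_I$ be the fiber product of the normal circle bundles of the $D_i$, $i\in I$, over $D_I\setminus\bigcup_{j\notin I}D_j$.
In particular $S_\emptyset=U$.
A \emph{type} is a vector $v\in\bbN^k$ whose support $I(v)$ satisfies $D_{I(v)}\neq\emptyset$.
We write
\[w(v)=\sum_iw_iv_i,\qquad a(v)=\sum_ia_iv_i.\]
The \emph{logarithmic cohomology} of $(X,D)$ is
\[H^*_{\log}=\bigoplus_vH^*(S_{I(v)};\bbF_2)\,t^v.\]
The product adds the types, and multiplies the coefficients after restricting them to the deeper stratum.
This commutative algebra is generated by the summands with $v\in\{0,1\}^k$, so it is finitely generated.
We write $t_i=1\cdot t^{\mathbf e_i}$, where $\mathbf e_i$ is the $i$-th basis vector.

We will make a particular choice of the auxiliary data in \cite[\S2]{GP}, so we recall them.

\begin{definition}\label{def:model}
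A \emph{standard model} for $(X,D)$ consists of the following.
\begin{enumerate}
\item A symplectic form $\omega$ on $X$, obtained from the K\"ahler form by a deformation through cohomologous symplectic forms for which all the $D_I$ are symplectic.
\item An $\omega$-regularization of $D$ in the sense of \cite{FMZ}.
It provides tubular neighborhoods $N_i$ of $D_i$, and functions $\rho_i$ on $N_i$ generating commuting Hamiltonian circle actions.
Each $N_I=\bigcap_{i\in I}N_i$ is a bundle $\pi_I\colon N_I\to D_I$ of polydiscs, with action-angle coordinates $(\rho_i,\varphi_i)_{i\in I}$ on the fibers.
For $J\subset I$, the map $\pi_J$ on $N_I$ sets the coordinates indexed by $J$ to zero.
\item A primitive $\theta$ of $\omega$ on $U$, in the Liouville deformation class of the affine variety, whose restriction to each fiber of $\pi_I$ is $\sum_{i\in I}(\rho_i-\frac{w_i}{2\pi})\,d\varphi_i$.
\end{enumerate}
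\end{definition}

The data (1) and (2) exist for every simple normal crossing divisor (\cite{FMZ}).
Given these, the primitive in (3) exists after shrinking the $N_i$ (\cite[\S5]{McLean_growth}, \cite[\S2.1]{GP}).

Starting from a standard model, Ganatra and Pomerleano construct Liouville domains $W_\ell\subset U$ and autonomous Hamiltonians $h_\ell$ on them, for $\ell\geq1$.
Near $\partial W_\ell$, the Hamiltonian $h_\ell$ is linear in the Liouville coordinate $R_\ell$, with slope tending to infinity with $\ell$.
Near any point, $h_\ell$ and $R_\ell$ are functions of those $\rho_i$ for which the point lies in $N_i$.
Every $1$-periodic orbit of $h_\ell$ in $W_\ell$ has a type $v$.
It is constant if $v=0$.
Otherwise it lies in a fiber of $\pi_{I(v)}$ and winds $-v_i$ times around $D_i$.
Finitely many types occur for each $\ell$.

Let $C_\ell$ be the Floer complex of a sufficiently small nondegenerate perturbation of $h_\ell$ supported near the orbits.
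It is defined using a generic $t$-dependent compatible almost complex structure $J$ which is of \emph{contact type} near $\partial W_\ell$, meaning that $dR_\ell\circ J=-\theta$.
Our conventions are $\omega(\cdot,X_h)=dh$ and
\begin{equation}\label{eq:floer}
\partial_su+J(\partial_tu-X_h)=0,
\end{equation}
with the input at $s=+\infty$ and the output at $s=-\infty$.
The trajectories stay in $W_\ell$ by the maximum principle.
Each generator of $C_\ell$ inherits a type $v$, and we call $w(v)$ its \emph{weight}.

\begin{theorem}[{\cite[Theorem 1.1 and \S\S2--4]{GP}}]\label{thm:GP}\leavevmode
\begin{enumerate}
\item The differential of $C_\ell$ does not increase the weight.
The associated graded complex is the direct sum of subcomplexes $C_{\ell,v}$ spanned by the generators of type $v$.
For each type occurring in $C_\ell$ we have $H^*(C_{\ell,v})\simeq H^*(S_{I(v)};\bbF_2)\,t^v$, compatibly with continuation maps.
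\item The direct limit over $\ell$ of the resulting spectral sequences is a multiplicative spectral sequence $(E_r,d_r)$, in which $d_r$ lowers the weight by $r$.
We have isomorphisms of algebras $E_1\simeq H^*_{\log}$ and $E_\infty\simeq\gr\SH^*(U)$, the first of which is given by (1).
\item Given a grading of $U$ with discrepancies $a_i$, we have
\begin{equation}\label{eq:degree}
\deg(\alpha\,t^v)=\deg\alpha+2a(v).
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
The constructions of \cite{GP} are independent of the grading, as noted there after Theorem 1.1, and \eqref{eq:degree} is written there for a holomorphic volume form.
The index computation only involves the homotopy class of $\Omega$ along a loop in a fiber of $\pi_I$.
Along such a loop, an arbitrary grading is homotopic to $\prod_{i\in I}z_i^{ea_i}$ times a local generator of $\cO(e(K_X+D))$, where $z_i$ is a local equation of $D_i$.
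So the formula holds for all gradings.
\end{remark}

\begin{example}\label{ex:bounded}
Suppose that $K_X+D\sim_\bbQ0$, and let $\Omega$ be a global generator of $\cO(e(K_X+D))$ for a suitable $e$.
All the discrepancies vanish.
Since $S_I$ is a manifold of dimension at most $2n$, the algebra $\SH^*(U)$ is concentrated in degrees between $0$ and $2n$.
\end{example}

\section{Filtration by pole order}\label{sec:filtration}

In this section, we show that a regular function on $U$ induces a second filtration on the complexes $C_\ell$.
No grading is needed here.

\subsection{Main result}
Let $(X,D)$ be a good compactification of $U$, and $f\colon X\to\bbP^1$ a nonconstant morphism with $f^{-1}(\infty)\subset D$.
Write
\[f^*(\infty)=\sum_ip_iD_i,\qquad p(v)=\sum_ip_iv_i.\]

\begin{theorem}\label{thm:filtration}
The standard model and the Floer data can be chosen so that the following holds for every $\ell$.
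If a generator of $C_\ell$ of type $v^-$ appears in the differential of a generator of type $v^+$, then $p(v^-)\leq p(v^+)$.
\end{theorem}

The difference $p(v^+)-p(v^-)$ should be thought of as the intersection number of a Floer trajectory with a general fiber of $f$.
However, some orbits of $h_\ell$ lie in this fiber, and the perturbed equation does not preserve it.
We therefore replace the intersection number by a function on the loop space which is monotone along unperturbed trajectories.

\subsection{A standard model adapted to a fiber}
Choose a general $c\in\bbC$, and let $M=f^{-1}(c)$.
By generic smoothness, $M$ is smooth and $D+M$ has simple normal crossings.
We have
\begin{equation}\label{eq:divisor}
\Div(f-c)=M-\sum_ip_iD_i.
\end{equation}
Choose $\omega$ and a regularization for the divisor $D+M$, giving $M$ the index $0$.
Forgetting this index, we obtain a regularization of $D$.
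For $I\subset\{1,\dots,k\}$, the function $\rho_0$ is constant on the fibers of $\pi_I$ contained in $N_0$, and the $0$-th circle action permutes these fibers preserving their standard forms.
All the circle actions preserve $M$.
If $p_i>0$, then $D_i\cap M=\emptyset$, so $N_i\cap N_0=\emptyset$.

\begin{lemma}\label{lem:primitive}
The primitive $\theta$ in Definition~\ref{def:model} can be chosen so that its Liouville vector field $Z$ is tangent to $M\cap U$.
\end{lemma}

\begin{proof}
Take any $\theta$ as in Definition~\ref{def:model}, and let $\bar\theta$ be its average over the $0$-th circle action on $N_0\cap U$.
Since the action is Hamiltonian, $\bar\theta=\theta+d\xi$ for a function $\xi$.
The forms $\theta$ and $\bar\theta$ have the same restriction to the fibers of each $\pi_I$ with $I\subset\{1,\dots,k\}$, so $\xi$ is constant on these fibers.

Let $\chi(\rho_0)$ be a cutoff function supported in $N_0$ and equal to $1$ near $M$.
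The forms $\theta+\tau\,d(\chi(\rho_0)\xi)$, for $0\leq\tau\leq1$, all have the same restriction to the fibers, so they form a Liouville deformation.
For $\tau=1$, the form is invariant under the $0$-th circle action near $M$.
Its Liouville vector field is then invariant as well, hence tangent to the fixed locus $M$.
\end{proof}

\begin{lemma}\label{lem:g}
After shrinking $N_1,\dots,N_k$, there exist a smooth function $g\colon U\to\bbC$ and $r_0>0$ with the following properties.
\begin{enumerate}
\item The function $g$ vanishes transversally along $M\cap U$, and $dg$ preserves the orientation of the normal bundle.
\item We have $\lvert g-(f-c)\rvert<\lvert f-c\rvert$ on $U\setminus M$.
\item The set $\{\lvert g\rvert<2r_0\}$ is contained in $N_0$.
On its intersection with $N_i$, for $1\leq i\leq k$, we have $dg(X_{\rho_i})=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta>0$ be small, and let $\chi_i$ be a function of $\rho_i$ with values in $[0,1]$, equal to $1$ for $\rho_i\leq\delta$ and to $0$ for $\rho_i\geq2\delta$.
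For a function $\psi$ defined near $M$ in $X$, put $T_i\psi=(1-\chi_i)\psi+\chi_i\psi_i$, where $\psi_i$ is the average of $\psi$ over the $i$-th circle action.
The operators $T_i$ commute.
Therefore
\[g'=T_1\cdots T_k(f-c)\]
is invariant under the $i$-th action on $\{\rho_i\leq\delta\}$, for every $i\geq1$.

The function $g'$ vanishes on $M$.
Along $M$, its differential is a convex combination of pullbacks of $df$ by the circle actions.
At a point of $M\cap D_i$, the $i$-th action preserves $TM$ and is the identity on $TD_i$.
These two subspaces span $TX$, so the action preserves $df$ at that point.
Hence $dg'\to df$ uniformly along the compact manifold $M$ as $\delta\to0$.

Fix a small $\delta$.
Then (1) and (2) hold for $g'$ on some tubular neighborhood of $M$ in $X$.
Using a cutoff function supported in this neighborhood, interpolate linearly between $g'$ near $M$ and $f-c$ away from $M$.
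The resulting function $g$ satisfies (1) and (2), and $\lvert g\rvert$ is bounded away from zero outside any neighborhood of $M$ in $X$.
So (3) holds for small $r_0$, once we shrink $N_i$ into $\{\rho_i<\delta\}$.
\end{proof}

We use this standard model for the rest of the section.
Fix $\ell$, and write $W$, $h$, $R$ for $W_\ell$, $h_\ell$, $R_\ell$.
At each point, $X_h$ is a linear combination of the $X_{\rho_i}$, so
\begin{equation}\label{eq:invariance}
dg(X_h)=0\quad\text{on }\{\lvert g\rvert<2r_0\}.
\end{equation}

\begin{lemma}\label{lem:J}
There is a compatible almost complex structure $J_0$ on $U$, of contact type near $\partial W$, such that $dg$ is complex linear at every point of $M\cap U$.
\end{lemma}

\begin{proof}
Let $\nu$ be the symplectic normal bundle of $M$.
By Lemma~\ref{lem:g}(1), the complex structure on $\nu$ pulled back by $dg$ is compatible with $\omega$.
We need $J_0$ to preserve $\nu$ and to induce this structure on it, as it then preserves $TM=\ker dg$ too.

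Near $\partial W$, the contact type condition says that $J_0Z=X_R$.
It imposes nothing on the symplectic complement of the plane spanned by $Z$ and $X_R$.
Both vector fields are tangent to $M$, the first by Lemma~\ref{lem:primitive} and the second because $R$ is a function of the $\rho_i$.
So $\nu$ lies in that complement, and the two requirements concern symplectically orthogonal subbundles.
Since spaces of compatible complex structures are contractible, they can be met simultaneously.
\end{proof}

\subsection{A monotone function on the loop space}

\begin{proposition}\label{prop:monotone}
There is a real function $\Psi$ on the space of smooth loops in $W$, continuous in the $C^1$-topology, with the following properties.
\begin{enumerate}
\item If $\gamma$ is a $1$-periodic orbit of $h$ of type $v$, then $\lvert\Psi(\gamma)-p(v)\rvert<\frac14$.
\item If $u\colon\bbR\times S^1\to W$ solves \eqref{eq:floer} for $(h,J_0)$, then $\Psi(u(s,\cdot))$ is nondecreasing in $s$.
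\end{enumerate}
\end{proposition}

\begin{proof}
Let $\epsilon>0$.
Since $\int_0^{r_0}dr/r$ diverges, there is a smooth function $b\colon[0,\infty)\to[0,1]$, equal to $0$ near $0$ and to $1$ on $[r_0,\infty)$, such that $0\leq r\,b'(r)\leq\epsilon$.
Define a smooth $1$-form on $U$ by
\[\lambda=\frac1{2\pi}\,b(\lvert g\rvert)\,d\arg g.\]
Its differential is supported in $\{\lvert g\rvert\leq r_0\}$, and is given by
\[d\lambda=\frac{b'(\lvert g\rvert)}{2\pi\lvert g\rvert}\,g^*(dx\wedge dy).\]

We first check that for an orbit $\gamma$ of type $v$,
\begin{equation}\label{eq:period}
\int_\gamma\lambda=p(v).
\end{equation}
This is clear for $v=0$, so let $v\neq0$.
If $\gamma$ meets $\{\lvert g\rvert\leq r_0\}$, then $g$ is constant on $\gamma$ by \eqref{eq:invariance}, and the integral vanishes.
In this case $N_i\cap N_0\neq\emptyset$ for all $i\in I(v)$, so $p(v)=0$ as well.
Otherwise the integral is the winding number of $g$ along $\gamma$, which equals that of $f-c$ by Lemma~\ref{lem:g}(2).
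The loop $\gamma$ bounds a disc in a fiber of $\pi_{I(v)}$.
This disc misses $M$, and has intersection number $-v_i$ with each $D_i$.
Now \eqref{eq:period} follows from \eqref{eq:divisor}.

Next, write $dg=\partial g+\bar\partial g$ with respect to $J_0$.
The form $\bar\partial g$ vanishes along $M$ by Lemma~\ref{lem:J}, and $g$ vanishes transversally along $M$ and nowhere else.
So $\lvert\bar\partial g\rvert^2\leq2\pi C\lvert g\rvert^2$ on the compact set $W$, for a constant $C>0$ independent of $\epsilon$.
For any tangent vector $\zeta$, we obtain
\begin{equation}\label{eq:almost-positive}
d\lambda(\zeta,J_0\zeta)=\frac{b'(\lvert g\rvert)}{2\pi\lvert g\rvert}\left(\lvert\partial g(\zeta)\rvert^2-\lvert\bar\partial g(\zeta)\rvert^2\right)\geq-C\epsilon\lvert\zeta\rvert^2.
\end{equation}

Let $\cA(\gamma)=\int_\gamma\theta-\int_0^1h(\gamma(t))\,dt$, and set
\[\Psi(\gamma)=\int_\gamma\lambda+C\epsilon\,\cA(\gamma).\]
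The function $\cA$ is bounded on the set of $1$-periodic orbits in $W$.
Hence (1) follows from \eqref{eq:period} when $\epsilon$ is small.

Let $u$ be as in (2), so that $\partial_tu=J_0\partial_su+X_h$.
By \eqref{eq:invariance} we have $d\lambda(\cdot,X_h)=0$.
Therefore
\[\frac d{ds}\Psi(u(s,\cdot))=\int_0^1\left(d\lambda(\partial_su,J_0\partial_su)+C\epsilon\lvert\partial_su\rvert^2\right)dt,\]
which is nonnegative by \eqref{eq:almost-positive}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:filtration}]
Regular Floer data exist arbitrarily close to $(h,J_0)$ in the $C^\infty$-topology.
It suffices to show that the conclusion holds for all those which are close enough.

Suppose not.
Since finitely many types occur, there are types $v^\pm$ with $p(v^-)>p(v^+)$, Floer data $(h^{(j)},J^{(j)})$ converging to $(h,J_0)$, and trajectories $u_j$ in $W$ for these data with input of type $v^+$ and output of type $v^-$.
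After passing to a subsequence, the asymptotic orbits converge to orbits of $h$ of the same types.
In particular the energies of the $u_j$ are bounded.

Put $\tau=p(v^+)+\frac12$.
By Proposition~\ref{prop:monotone}(1), for large $j$ the function $\Psi(u_j(s,\cdot))$ is greater than $\tau$ for $s\ll0$ and less than $\tau$ for $s\gg0$.
Translating in $s$, we may assume that it equals $\tau$ at $s=0$ and is at most $\tau$ for all $s\geq0$.

The form $\omega$ is exact on $U$, so no bubbling occurs.
A subsequence of $(u_j)$ thus converges in $C^\infty_{\mathrm{loc}}$ to a finite energy solution $u$ for $(h,J_0)$.
We have $\Psi(u(0,\cdot))=\tau$, and $\Psi(u(s,\cdot))\leq\tau$ for $s\geq0$.
By Proposition~\ref{prop:monotone}(2), $\Psi(u(s,\cdot))=\tau$ for all $s\geq0$.
Since $u$ has finite energy, the loops $u(s,\cdot)$ converge smoothly to a $1$-periodic orbit $\gamma$ of $h$ along some sequence $s\to+\infty$.
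Then $\Psi(\gamma)=\tau\in\bbZ+\frac12$, which contradicts Proposition~\ref{prop:monotone}(1).
\end{proof}

\section{Non-nilpotent classes in symplectic cohomology}

In this section, we prove the following theorem.

\begin{theorem}\label{thm:nonnilpotent}
Let $U$ be a smooth affine variety with $\kb(U)\geq1$.
For every grading of $U$, the algebra $\SH^*(U)$ contains a non-nilpotent homogeneous element of positive degree.
In particular, $\SH^*(U)$ is nonzero in arbitrarily large degrees.
\end{theorem}

We first reduce the theorem to finding a class on the first page none of whose powers is a boundary.
We then produce such a class using Theorem~\ref{thm:filtration}.

\subsection{Spectral sequences in characteristic two}
Let $(E_r,d_r)_{r\geq1}$ be a spectral sequence of commutative $\bbF_2$-algebras, bigraded by a weight $\wt\in\bbN$ and a degree $\deg\in\bbQ$.
We assume that $d_r$ is a derivation which lowers the weight by $r$ and raises the degree by $1$.
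As usual we write $E_r=Z_r/B_r$, where
\[0=B_1\subset B_2\subset\dots\subset Z_2\subset Z_1=E_1.\]
Each $Z_r$ is a subalgebra of $E_1$, and $B_r$ is an ideal of $Z_r$.
Put $Z_\infty=\bigcap_rZ_r$, $B_\infty=\bigcup_rB_r$ and $E_\infty=Z_\infty/B_\infty$.

\begin{definition}
A bihomogeneous element $x\in E_1$ is \emph{persistent} if no positive power of $x$ lies in $B_\infty$.
\end{definition}

Note that a persistent element is not required to be a cycle.

\begin{lemma}\label{lem:frobenius}
Assume that $E_1$ is a finitely generated algebra whose weight zero part is finite dimensional.
If $E_1$ contains a persistent element of positive degree, then $E_\infty$ contains a non-nilpotent bihomogeneous element of positive degree.
\end{lemma}

\begin{proof}
A derivation in characteristic $2$ kills squares.
By induction on $r$, we obtain
\begin{equation}\label{eq:squares}
x^{2^{r-1}}\in Z_r\quad\text{for all }x\in E_1.
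\end{equation}
If $x^j\in B_r$, then $x^q\in B_r$ for every power $q$ of $2$ with $q\geq2^{r-1}j$.
Indeed, $x^q$ is the product of $(x^j)^{2^{r-1}}\in B_r$ with a power of $x^{2^{r-1}}\in Z_r$.

Choose bihomogeneous generators $x_1,\dots,x_m$ of $E_1$.
By the above, there are $r_0$ and $q$ such that $x_i^q\in Z_{r_0}$ for all $i$, and $x_i^q\in B_{r_0}$ whenever $x_i$ is not persistent.
The algebra $E_1$ is a finite module over the noetherian subalgebra generated by the $x_i^q$.
Hence so are its submodule $Z_{r_0}$ and the quotient $E_{r_0}$.
The elements $x_i^q$ with $x_i$ not persistent act by zero on $E_{r_0}$.
So $E_{r_0}$ is a finite module over the algebra generated by the $x_i^q$ with $x_i$ persistent.

An element of weight zero and nonzero degree is nilpotent, so it is not persistent.
Thus there is a smallest number $\sigma\geq0$ such that $\deg x_i\leq\sigma\wt x_i$ for all persistent $x_i$.
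By the finiteness just proved, there is a constant $C$ such that
\begin{equation}\label{eq:line}
\deg y\leq\sigma\wt y+C
\end{equation}
for every nonzero bihomogeneous $y\in E_{r_0}$.
The same bound holds on all later pages.

By \eqref{eq:squares}, the powers of a persistent element of positive degree give nonzero classes in $E_{r_0}$ of arbitrarily large degree.
So $\sigma>0$.
By the minimality of $\sigma$, there is a persistent generator $x$ with $\deg x=\sigma\wt x>0$.

Choose $r_1>\max(r_0,C/\sigma)$, and let $z=x^{2^{r_1-1}}\in Z_{r_1}$.
Suppose that $z\in Z_r$ for some $r\geq r_1$.
The class $d_r[z]$ has weight $\wt z-r$ and degree
\[\sigma\wt z+1>\sigma(\wt z-r)+C.\]
It vanishes by \eqref{eq:line}, so $z\in Z_{r+1}$.
We conclude that $z\in Z_\infty$.
Since $x$ is persistent, the class of $z$ in $E_\infty$ is not nilpotent.
\end{proof}

\subsection{A persistent class of positive degree}
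Assume that $\kb(U)\geq1$, and fix a grading of $U$.

\begin{lemma}\label{lem:function}
There exist a good compactification $(X,D)$ of $U$, a nonconstant morphism $f\colon X\to\bbP^1$ with $f^*(\infty)=\sum_ip_iD_i$, and a numbering of the components of $D$, such that $a_1>0$ and
\[p(v)\geq jp_1\implies a(v)\geq ja_1\]
for every type $v$ and every integer $j\geq1$.
\end{lemma}

\begin{proof}
Start with any good compactification, and let $L=\sum_ia_iD_i$ be as in \eqref{eq:L}.
By Lemmas~\ref{lem:discrepancy} and~\ref{lem:klt}, we have $L\sim_\bbQ K_X+\Delta$ with $(X,\Delta)$ klt, and $K_X+D$ differs from $K_X+\Delta$ by a numerically trivial $\bbQ$-divisor $P$.
By Campana-Koziarz-P\u aun \cite{CKP}, we have $\kappa(K_X+\Delta)\geq\kappa(K_X+\Delta+P)$ for every log canonical pair $(X,\Delta)$ and every numerically trivial $P$.
Hence $\kappa(L)\geq\kb(U)\geq1$.
So there are $m\geq1$ and a nonconstant rational function $f$ with
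\begin{equation}\label{eq:section}
\Div(f)+mL\geq0.
\end{equation}
Since $L$ is supported on $D$, the function $f$ is regular on $U$.
After blowups with centers over $D$, it extends to a morphism $X\to\bbP^1$.
The inequality \eqref{eq:section} is preserved, by Lemma~\ref{lem:discrepancy}.

Some $p_i$ is positive, and $ma_i\geq p_i$ for every such $i$.
Number the components so that
\[\mu=\min\{a_i/p_i\mid p_i>0\}\]
is attained at $i=1$.
Then $\mu>0$ and $a_1=\mu p_1>0$.

Let $v$ be a type with $p(v)\geq jp_1>0$.
Then the nonempty stratum $D_{I(v)}$ lies in $f^{-1}(\infty)$.
Therefore no $D_i$ with $i\in I(v)$ is contained in $f^{-1}(0)$.
If $i\in I(v)$ and $p_i=0$, it follows that $\ord_{D_i}f=0$, and $a_i\geq0$ by \eqref{eq:section}.
Thus $a_i\geq\mu p_i$ for all $i\in I(v)$, and $a(v)\geq\mu p(v)\geq ja_1$.
\end{proof}

Fix $(X,D)$ and $f$ as in Lemma~\ref{lem:function}.
We form the spectral sequence of Theorem~\ref{thm:GP} with the data provided by Theorem~\ref{thm:filtration}.

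\begin{proposition}\label{prop:persistent}
The class $t_1\in E_1$ is persistent.
\end{proposition}

\begin{proof}
Suppose that $t_1^j\in B_r$ for some $j\geq1$ and some $r$.
Direct limits are exact, so $t_1^j\in B_r(C_\ell)$ for some $\ell$.
Here $B_r(C_\ell)\subset E_1(C_\ell)$ refers to the spectral sequence of the weight filtration on $C_\ell$.

By Theorem~\ref{thm:filtration}, the generators whose type satisfies $p(v)<jp_1$ span a subcomplex of $C_\ell$.
Let $Q$ be the quotient complex, with the induced weight filtration.
By Theorem~\ref{thm:GP}(1), the map $E_1(C_\ell)\to E_1(Q)$ is the projection onto the summands $H^*(S_{I(v)};\bbF_2)\,t^v$ with $p(v)\geq jp_1$.
So $t_1^j$ maps to a nonzero element of $B_r(Q)$, of degree $2ja_1$.

On the other hand, by \eqref{eq:degree} and Lemma~\ref{lem:function}, $E_1(Q)$ is concentrated in degrees at least $2ja_1$.
Hence every page of the spectral sequence of $Q$ vanishes in degree $2ja_1-1$, and $B_r(Q)$ vanishes in degree $2ja_1$.
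This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonnilpotent}]
The algebra $E_1\simeq H^*_{\log}$ is finitely generated, and its weight zero part is $H^*(U;\bbF_2)$.
By Proposition~\ref{prop:persistent}, it contains a persistent element of degree $2a_1>0$.
Lemma~\ref{lem:frobenius} gives a non-nilpotent bihomogeneous element of positive degree in $E_\infty\simeq\gr\SH^*(U)$.
Any lift of it to $\SH^*(U)$ of the same degree is non-nilpotent.
\end{proof}

\section{Application: log Calabi-Yau varieties}

In this section, we prove Theorem~\ref{intro:logCY} and its corollaries.
We begin with the auxiliary statement needed to exclude negative logarithmic Kodaira dimension.

\subsection{Affine lines}\label{subsec:lines}
Let $(W,\theta)$ be a Liouville domain.
A compatible almost complex structure $J$ on $W$ is \emph{convex} if $d\phi\circ J=-\theta$ near $\partial W$, for a function $\phi$ which has $\partial W$ as a regular level set and attains its maximum there.
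Following \cite[\S2]{McLean_uniruled}, the domain $W$ is \emph{$(1,\Lambda)$-uniruled} if, for every convex $J$ and every interior point near which $J$ is integrable, there is a proper $J$-holomorphic map from a genus zero surface with $b_1=0$ to the interior of $W$, of area at most $\Lambda$ and passing through that point.

\begin{theorem}[{\cite[Theorems 2.3 and 2.5, Lemma 7.1]{McLean_uniruled}}]\label{thm:McLean}
Let $U$ and $V$ be symplectomorphic smooth affine varieties.
If the Liouville domain of $V$ is $(1,\Lambda)$-uniruled for some $\Lambda$, then $U$ is covered by images of nonconstant morphisms from $\bbA^1$, and $\kb(U)=-\infty$.
\end{theorem}

\begin{proposition}\label{prop:negative}
Let $U$ and $V$ be symplectomorphic smooth affine varieties.
If $\kb(U)\geq0$, then $\kb(V)\geq0$.
\end{proposition}

\begin{proof}
Assume that $\kb(V)=-\infty$.
Let $(X,D)$ be a good compactification of $V$, with complex structure $J_X$ and K\"ahler form $\omega$ in the class of $H$.
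Let $W\subset V$ be the associated Liouville domain.
By Theorem~\ref{thm:McLean}, it suffices to show that $W$ is $(1,\Lambda)$-uniruled for some $\Lambda$.

Call a compatible almost complex structure $J$ on $X$ \emph{admissible} if it agrees with $J_X$ near $D$.
A \emph{$J$-line} is a nonconstant $J$-holomorphic sphere in $X$ for which the preimage of $D$ is a single point.

\smallskip\noindent\emph{Step 1: algebraic lines.}
By Lemma~\ref{lem:klt} and the nonvanishing theorem \cite[Theorem D]{BCHM}, the divisor $K_X+D$ is not pseudo-effective.
By \cite{BDPP}, there is a covering family of irreducible curves $C$ with $(K_X+D)\cdot C<0$.
By \cite[Theorem 1.1]{CT}, if such a curve is not contained in $D$, then all but finitely many of its points lie on a $J_X$-line.
The $J_X$-lines form countably many algebraic families.
One of these families is dominant, since otherwise a curve $C$ through a very general point would meet their union in a countable set.

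Fix a very general point $x\in V$.
Let $\beta$ be the class of a $J_X$-line through $x$ of minimal $H$-degree, and put $\Lambda=H\cdot\beta$ and $v_i=D_i\cdot\beta$.

\smallskip\noindent\emph{Step 2: twisted stable maps contain lines.}
Let $\cX_r$ be the orbifold obtained from $X$ by taking an $r$-th root of each $D_i$, and let $\cL_i$ be the tautological root of $\cO(D_i)$.
Every admissible $J$ lifts to $\cX_r$.
It is compatible with an orbifold symplectic form obtained from $\omega$ by a small exact modification near $D$.
Consider the genus zero twisted stable $J$-holomorphic maps to $\cX_r$ of class $\beta$, with one untwisted marked point $z_0$, and one marked point $z_\infty$ at which $\cL_i$ has age $v_i/r$ for all $i$.
For $y\in V$, let $\cM_r(J,y)$ be the space of those sending $z_0$ to $y$.

We claim that for $r$ large, depending on $J$, every element of $\cM_r(J,y)$ has a component which is a $J$-line through $y$.
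By Gromov compactness, the connected genus zero $J$-holomorphic curves in $X$ of area at most $\Lambda$ represent finitely many homology classes.
Take $r$ larger than twice the absolute value of each of their intersection numbers with the $D_i$.

Let $C_0$ be a nonconstant component passing through $y$.
Let $z\in C_0$ be a point mapping to $D$, with contact orders $c_i\geq0$ along the $D_i$, not all zero.
Let $T$ be the subtree of the domain attached to $C_0$ at $z$, or $T=\{z\}$ if $z$ is not a node.
Suppose that $z_\infty\notin T$.
The age of $\cL_i$ at $z\in C_0$ is $c_i/r$ modulo $\bbZ$, the nodes are balanced, and the degree of a line bundle on a twisted curve is the sum of its ages modulo $\bbZ$.
Hence
\[D_i\cdot T+c_i\equiv0\pmod r.\]
Since $0\leq c_i\leq D_i\cdot C_0$, our choice of $r$ forces $D_i\cdot T=-c_i$ for all $i$.
Then $T$ has area $H\cdot T=-\sum_iw_ic_i<0$, which is absurd.
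So $z_\infty\in T$, and there is at most one such point $z$.
There is at least one because $H\cdot C_0>0$, proving the claim.

\smallskip\noindent\emph{Step 3: a nonzero invariant.}
Consider $\cM=\cM_r(J_X,x)$ for $r$ large.
It is compact, and it is nonempty because the line chosen in Step 1 lifts to $\cX_r$.
By Step 2 and the minimality of $\Lambda$, each element of $\cM$ has exactly one nonconstant component.
A maximal contracted subtree would have to contain both marked points by stability, which is impossible since $z_\infty$ maps to $D$.
So $\cM$ parametrizes the morphisms $(\bbA^1,0)\to(V,x)$ of class $\beta$, up to rescaling $\bbA^1$.

Since $x$ is very general, for $u\in\cM$ the bundle $u^*T\cX_r$ is generically generated by global sections.
Its pushforward to the coarse curve $\bbP^1$ is then a sum of line bundles of nonnegative degrees, so $H^1(u^*T\cX_r(-z_0))=0$.
Thus $\cM$ is cut out transversally, and is smooth of the expected dimension $d$.

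Let $\psi$ be the first Chern class of the cotangent line at $z_0$.
Embed $V$ in an affine space with $x$ at the origin.
The $j$-th Taylor coefficients of the coordinates of $u$ are sections of the $j$-th power of the cotangent line.
Finitely many of them define an injective morphism from $\cM$ to a weighted projective space, so $\psi$ is ample and $\int_\cM\psi^d>0$.

This number is an orbifold Gromov-Witten invariant of $\cX_r$, with a point constraint at $z_0$.
By \cite{CR}, it depends neither on the almost complex structure nor on the point.
Hence for every admissible $J$, every $y\in V$ and $r$ large, the space $\cM_r(J,y)$ is nonempty.
By Step 2, there is a $J$-line of area at most $\Lambda$ through $y$.

\smallskip\noindent\emph{Step 4: restriction to $W$.}
Let $J$ be convex on $W$, with associated function $\phi$, and let $y$ be an interior point.
Extend $J$ to an admissible structure on $X$.
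Step 3 gives a proper $J$-holomorphic map $u\colon\bbC\to V$ through $y$, of area at most $\Lambda$.
Let $W'$ be a slightly smaller domain bounded by a level set of $\phi$ transverse to $u$.
By the integrated maximum principle (\cite[Lemma 7.2]{AS}), $u^{-1}(V\setminus\operatorname{int}W')$ has no compact component.
So the components of $u^{-1}(\operatorname{int}W')$ are simply connected.
Letting $W'$ increase to $W$, we see that the components of $u^{-1}(\operatorname{int}W)$ are simply connected too.
The one through $y$ is the required curve.
\end{proof}

\subsection{The invariance theorem}

\begin{theorem}\label{thm:logCY}
Let $U$ and $V$ be symplectomorphic smooth affine varieties.
If $U$ is log Calabi-Yau, then $\kb(V)=0$.
\end{theorem}

\begin{proof}
Give $U$ the grading of Example~\ref{ex:bounded}, and transport it to $V$ by an exact symplectomorphism.
Then $\SH^*(V)\simeq\SH^*(U)$ vanishes in degrees greater than $2n$.
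Theorem~\ref{thm:nonnilpotent} implies that $\kb(V)\leq0$.
Since $\kb(U)=0$, Proposition~\ref{prop:negative} gives $\kb(V)\geq0$.
\end{proof}

\begin{remark}
It suffices to assume that some finite \'etale cover of $U$ is log Calabi-Yau.
Indeed, the symplectomorphism lifts to the corresponding finite \'etale cover of $V$, and $\kb$ is invariant under such covers.
The theorem also applies when $U$ and $V$ are biholomorphic, because they are then symplectomorphic (see \cite[Chapter 11]{CE}).
\end{remark}

\subsection{Minimal models and cotangent bundles}

\begin{corollary}\label{cor:nef}
Let $(X,D)$ be a good compactification of a smooth affine variety $V$ with $K_X+D$ nef.
If $V$ is symplectomorphic to a log Calabi-Yau variety, then $K_X+D\sim_\bbQ0$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:klt}, $K_X+D\sim_\bbQ K_X+\Delta$ for a klt pair with big boundary.
Such a divisor is semiample as soon as it is nef (\cite[Corollary 3.9.2]{BCHM}).
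Its Iitaka dimension is zero by Theorem~\ref{thm:logCY}, so it is $\bbQ$-linearly trivial.
\end{proof}

\begin{corollary}\label{cor:cotangent}
Let $V$ be a smooth affine variety of dimension $n$ such that $\widehat V$ is symplectomorphic to $T^*Q$, for a closed manifold $Q$.
Then $\kb(V)\leq0$.
\end{corollary}

\begin{proof}
The square of the canonical bundle of $T^*Q$ has a natural trivialization.
For this grading, Viterbo's theorem identifies $\SH^*(T^*Q)$ with the homology $H_{n-*}(\mathcal LQ;\bbF_2)$ of the free loop space (see \cite{Abouzaid}).
This vanishes in degrees greater than $n$, and we conclude by Theorem~\ref{thm:nonnilpotent}.
\end{proof}

Both remaining values occur: the torus $(\bbC^*)^n$ has $\kb=0$, and for $n\geq2$ the affine quadric, which is symplectomorphic to $T^*S^n$, has $\kb=-\infty$.

\end{document}
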